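\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\V}{\mathcal V}
\DeclareMathOperator{\conv}{conv}

\title{Weak Epsilon-Nets in Higher Dimensions\\ from Low-Dimensional Simplices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A weak $\eps$-net for a finite set $P\subset\R^d$ is a set of points that meets every convex set containing at least $\eps|P|$ points of $P$. We prove that, for $d\ge3$ and any $\gamma>0$, every $P$ has a weak $\eps$-net of size $O(\eps^{-\alpha_d-\gamma})$, where
\[
\alpha_d=\begin{cases} d-1&\text{if } 3\le d\le 10,\\ d-2&\text{if } d\ge 11.\end{cases}
\]
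The best previous exponents, due to Rubin, were $2.558$ for $d=3$, $3.48$ for $d=4$, and slightly less than $d-1/2$ for $d\ge5$. For sets with integer coordinates of size at most $U$ we obtain the exponent $\lceil (d+1)/2\rceil$, up to factors polylogarithmic in $U$ and $1/\eps$. The optimal exponent remains unknown.
\end{abstract}

\section{Introduction}

\subsection{Background}

\paragraph{Strong and weak $\eps$-nets.}
An $\eps$-net for a finite point set $P$ has to meet every range, from a given family, that contains an $\eps$-fraction of $P$. For ranges of bounded complexity, Haussler and Welzl \cite{HW} showed that $O(\frac1\eps\log\frac1\eps)$ points of $P$ suffice. For arbitrary convex ranges the net must be allowed to leave $P$, and it is then called \emph{weak}. Let $f_d(\eps)$ be the least number such that every finite $P\subset\R^d$ has a weak $\eps$-net of at most that size. Alon, B\'ar\'any, F\"uredi and Kleitman \cite{ABFK} proved that $f_d(\eps)$ is finite, a fact that underlies the $(p,q)$-theorem of Alon and Kleitman \cite{AK}.

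\paragraph{Upper bounds.}
Chazelle et al.\ \cite{CEGGSW} bounded $f_d(\eps)$ by $\eps^{-d}$ times a polylogarithmic factor, and Matou\v sek and Wagner \cite{MW} gave a simpler construction. Rubin was the first to lower the exponent $d$. Up to an arbitrarily small additive term, he obtained $3/2$ in the plane \cite{Rubin2}, and $2.558$, $3.48$ and $(d+\sqrt{d^2-2d})/2$ for $d=3$, $d=4$ and $d\ge5$, respectively \cite{Rubin}. To our knowledge these are the best bounds to date. For $d\ge3$ they all exceed $d-1$, a value that \cite{Rubin} singles out as the next major obstacle.

\paragraph{Lower bounds.}
Bukh, Matou\v sek and Nivasch \cite{BMN} proved $f_d(\eps)=\Omega(\frac1\eps\log^{d-1}\frac1\eps)$. Recently Bhore, Browne and Zheng \cite{BBZ} showed that the exponent is at least $3/2$ for $d=3$, and at least $\sqrt{d/2}-O(1)$ in general.

\subsection{Our result}

\begin{theorem}\label{thm:main}
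Let $\alpha_d=d-1$ for $3\le d\le10$, and $\alpha_d=d-2$ for $d\ge11$. Then $f_d(\eps)=O(\eps^{-\alpha_d-\gamma})$ for every $\gamma>0$, with a constant that depends on $d$ and $\gamma$.
\end{theorem}

In particular, the exponent in $\R^3$ lies between $3/2$ and $2$. When the coordinates are short, the same method nearly halves the exponent.

\begin{theorem}\label{thm:grid}
Let $d\ge2$, $k=\lceil(d+1)/2\rceil$, $U\ge2$ and $T=\eps^{-k}\log^{k-1}U$. Every $P\subseteq\{1,\dots,U\}^d$ has a weak $\eps$-net of size $O(T\log 2T)$, with a constant that depends only on $d$.
\end{theorem}

One would like the exponent $\lceil(d+1)/2\rceil$ for all point sets. Theorem~\ref{thm:main} gives this for $d=3$ and $d=4$. We have not been able to prove it for larger $d$; Section~\ref{sec:final} describes the difficulty.

\paragraph{Proof overview.}
A random $k$-tuple of points of $P$ falls in a given heavy convex set $K$ with probability at least $\eps^k$. Suppose that from the tuple alone we can name a point that often lies in one fixed simplex inside $K$. Then the theorem of Haussler and Welzl gives a net of size roughly $\eps^{-k}$. The constructions in \cite{CEGGSW,Rubin} work with $k=d$. Since the smaller side of a Radon partition has at most $d/2+1$ points, a much smaller $k$ should do. The problem is to name the right barycentric weights without knowing $K$.

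By Ramsey's theorem, a constant fraction of $K\cap P$ is arranged like a rapidly growing curve, in coordinates that depend on $K$. In these coordinates the weights are explicit. Following \cite{MW,Rubin}, a recursion of exponent $j$ removes the sets that look flat in a projection to $\R^j$. For the other sets, all but $d-j$ of the coordinates can be fixed in advance. One unknown coordinate turns out to be harmless, which gives the exponent $d-1$ for $d\ge4$. With two unknown coordinates one weight may have to be guessed. An algebraic counting argument shows that about $1/\eps$ guesses suffice, which gives the exponent $d-2$ for large $d$.

For $d=3$ we use Rubin's distinction between punctured and hollow sets. Punctured sets are pierced by points on segments. Hollow sets are handled by a recursion based on shallow cuttings.

\subsection{Paper organization}
Section~\ref{sec:prelim} collects the tools. Section~\ref{sec:select} contains the construction from low-dimensional simplices and the proof of Theorem~\ref{thm:grid}. Section~\ref{sec:main} derives Theorem~\ref{thm:main} from that construction and from three statements, which are proved in Sections~\ref{sec:guess}, \ref{sec:punct} and~\ref{sec:hollow}.

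\section{Geometric preliminaries}\label{sec:prelim}

\subsection{Basic notation}
Logarithms are binary, and $\tilde O(\cdot)$ hides powers of $\log(2/\eps)$. We write $f=f_d$, and set $f(\eps)=0$ for $\eps>1$. Let $n=|P|$. A subset $X\subseteq P$ is \emph{$\eps$-heavy} if $|X|\ge\eps n$. A set of points \emph{pierces} $X$ if it meets $\conv X$. We put $\mu_X(B)=|X\cap B|/|X|$, and let $\pi_j$ be the projection to the first $j$ coordinates.

\paragraph{General position.}
Except in Theorem~\ref{thm:grid}, we assume that $n$ is as large as we like in terms of all other parameters, and that $P$ and its projections are in general position. To justify this, replace each point by many copies and perturb them. A net for the new set may be taken inside its convex hull. As the perturbation tends to zero, a subsequence of these nets converges to a net for $P$.

\subsection{Strong $\eps$-nets and lists}

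\begin{theorem}[\cite{HW}]\label{thm:HW}
Fix $b$ and let $0<\nu\le1$. Every finite multiset $Z$ in $\R^d$ contains $O(\nu^{-1}\log(2/\nu))$ points that meet each intersection of at most $b$ open or closed halfspaces containing at least $\nu|Z|$ elements of $Z$.
\end{theorem}

Suppose that every tuple $\sigma\in P^k$ is assigned a \emph{list} $Z(\sigma)$ of at most $T$ points of $\R^d$. We say that the lists \emph{$\beta$-serve} $X$ if there is a set $S\subseteq X$ with $|S|\le d+3$ such that $Z(\sigma)$ meets $\conv S$ for at least $\beta|X|^k$ tuples $\sigma\in X^k$. Tuples of length less than $k$ may be used as well, by adding to $Z(\sigma)$ the lists of the prefixes of $\sigma$.

\begin{lemma}\label{lem:lists}
The $\eps$-heavy sets that are $\beta$-served can be pierced by $O(\nu^{-1}\log(2/\nu))$ points, where $\nu=\beta\eps^k/T$.
\end{lemma}
\begin{proof}
Apply Theorem~\ref{thm:HW} to the multiset union of the lists. It has at most $Tn^k$ elements, and at least $\beta\eps^kn^k$ of them lie in $\conv S$.
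\end{proof}

\subsection{Simplicial partitions and shallow cuttings}

\begin{theorem}[Matou\v sek \cite{Mat1}]
Let $j\ge2$ and $s\ge1$. Every sufficiently large set of $n$ points in general position in $\R^j$ can be divided into at most $s$ parts, each of at most $4n/s$ points and each enclosed in an open simplex, so that every hyperplane meets $O(s^{1-1/j})$ of the simplices.
\end{theorem}

Applying this to $\pi_j(P)$ gives a partition $\V_j(P,s)$ of $P$. As in \cite{Rubin}, a set $X\subseteq P$ is \emph{$\eta$-narrow} if, for some hyperplane of $\R^j$, the parts whose simplices it meets contain at least $\eta|X|$ points of $X$. Otherwise $X$ is \emph{$\eta$-spread}.

\begin{lemma}\label{lem:narrow}
(a) The $\eta$-narrow $\eps$-heavy sets can be pierced by $s\cdot f(c_0\eta s^{1/j}\eps)$ points, where $c_0>0$ depends only on $j$.

(b) Let $P$ be colored with $m$ colors. The $\eta$-spread $\eps$-heavy sets can be divided into a number of \emph{classes} that depends only on $s,m,\eta$, with the following property. If $X,X'$ are in the same class, $B$ is a union of color classes, and $Q\subseteq\R^j$ is an intersection of $b$ halfspaces, then
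\[
|\mu_X(B\cap\pi_j^{-1}Q)-\mu_{X'}(B\cap\pi_j^{-1}Q)|\le(b+1)\eta .
\]
\end{lemma}
\begin{proof}
(a) A narrow heavy set has $\Omega(\eta\eps n/s^{1-1/j})$ points in one part. So it suffices to take a weak $(c_0\eta s^{1/j}\eps)$-net for every part.

(b) Record the $\mu_X$-measure of each color within each part. Group the sets so that, within a class, these vectors differ by at most $\eta$ in the $\ell_1$-norm. Let $P^Q$ be the union of the parts whose simplices lie in $Q$. Every other simplex that meets $Q$ is met by one of the $b$ bounding hyperplanes. Hence
\[
\mu_X(B\cap\pi_j^{-1}Q)\ge\mu_X(B\cap P^Q)\ge\mu_{X'}(B\cap P^Q)-\eta\ge\mu_{X'}(B\cap\pi_j^{-1}Q)-(b+1)\eta.\qedhere
\]
\end{proof}

Unless a coloring is specified we use one color. We also need the shallow cutting lemma, in its dual form.

\begin{theorem}[Matou\v sek \cite{Mat2}]\label{thm:shallow}
Let $Y\subset\R^3$ be finite and in general position, and let $m\ge1$. There are $O(1+|Y|/m)$ subsets of $Y$, each of size $O(m)$, such that for every halfspace $h$ with $|Y\cap h|\le m$, one of them contains $Y\cap h$.
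\end{theorem}

\subsection{Stretched sequences}
Given affine functions $y_0,\dots,y_d$ on $\R^d$, put $r_c=\log(y_c/y_{c-1})$ for $1\le c\le d$. Nonempty sets $A_1,\dots,A_q$ are \emph{$\Lambda$-stretched} if all the $y_c$ are positive on them and
\[
r_c(p')\ge r_c(p)+\Lambda\qquad\text{for all } c,\ p\in A_i,\ p'\in A_{i+1}.
\]
The property is preserved by \emph{reversal}, which reverses the order of both the sets and the functions. The \emph{box} of a finite $A_i$ consists of the points where all $y_c$ are positive and every $r_c$ lies between its minimum and maximum on $A_i$. A box is an intersection of $3d+1$ halfspaces, and the boxes are again $\Lambda$-stretched.

The next lemma is a form of a theorem of P\'or \cite{Por}; see also \cite{BM,BLN}. We include a proof because we need the functions explicitly. In determinants, a point $x$ stands for the column $(1,x)$.

\begin{lemma}\label{lem:seq}
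For all $q$ and $\Lambda$, every long enough sequence in general position in $\R^d$ has a subsequence $e_1,\dots,e_d,p_1,\dots,p_q,e'_1,\dots,e'_d$ in which $p_1,\dots,p_q$ are $\Lambda$-stretched with respect to
\[
y_c(x)=\pm\det(e_1,\dots,e_c,x,e'_{c+1},\dots,e'_d),\qquad 0\le c\le d.
\]
The sign is that of $\det(e_1,\dots,e_d,e'_d)$.
\end{lemma}
\begin{proof}
Consider a subsequence $x_1,\dots,x_{d+3}$ and an index $1\le c\le d$. For two of the four points $x_c,\dots,x_{c+3}$, let $[\cdot,\cdot]$ be the absolute determinant of these two together with the $d-1$ points outside the four. Put
\[
\mathrm{cr}_c=\frac{[x_c,x_{c+2}]\,[x_{c+1},x_{c+3}]}{[x_c,x_{c+1}]\,[x_{c+2},x_{c+3}]}.
\]
By Ramsey's theorem, pass to a long subsequence in which all $(d+1)$-tuples have the same orientation, and in which, for each $c$, the inequality $\mathrm{cr}_c\ge2^\Lambda$ holds always or never.

We claim that it always holds. Factor out the span of the first $c-1$ and the last $d-c$ points. The $M$ points in between become planar vectors in angular order in an open halfplane. After positive rescaling, which preserves $\mathrm{cr}_c$, they are $(1,\tau_i)$ with $\tau_1<\dots<\tau_M$. By symmetry, assume that the smallest gap is $\tau_{i+1}-\tau_i$ with $i\le M/2$. The quadruple $i,i+1,M-1,M$ has
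\[
\mathrm{cr}_c\ge\frac{\tau_{M-1}-\tau_i}{\tau_{i+1}-\tau_i}\ge M/2-1,
\]
which proves the claim for large $M$.

Take any $q+2d$ points of the subsequence. Then $y_c(p_i)>0$, and $r_c(p_{i+1})-r_c(p_i)$ equals $\log\mathrm{cr}_c$ of the tuple $(e_1,\dots,e_c,p_i,p_{i+1},e'_c,\dots,e'_d)$.
\end{proof}

\begin{lemma}\label{lem:frac}
For all $q$ and $\Lambda$ there is an $L$ with the following property. Let $X_1,\dots,X_L$ be subsets of a finite set in general position in $\R^d$, each of size at least $L^2$. Then there are indices $i_1<\dots<i_q$ and sets $A_t\subseteq X_{i_t}$, with $|A_t|\ge2^{-L-1}|X_{i_t}|$, that are $\Lambda$-stretched with respect to some affine functions.
\end{lemma}
\begin{proof}
Choose $x_i\in X_i$ uniformly and independently. With probability at least $1/2$ they are distinct, and Lemma~\ref{lem:seq} gives a subsequence with $2q-1$ stretched points. Some fixed set of indices succeeds with probability at least $2^{-L-1}$. Fix the $2d$ points that define the functions, and the even-numbered stretched points, so that the conditional probability of success is still that large. Let $A_t$ consist of the values that the $t$-th odd-numbered point takes in successful outcomes. Consecutive sets $A_t$ are separated in every $r_c$ by the fixed point between them.
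\end{proof}

\subsection{Radon points of a stretched sequence}
From now on,
\[
\xi=(100d)^{-2},\qquad \Gamma_0=\log(1/\xi),\qquad \Gamma=100\,\Gamma_0.
\]
The following computation is in the spirit of stair-convexity \cite{BMN}.

Fix affine functions $y_0,\dots,y_d$ and reals $t_1,\dots,t_d$. For a point $p$ at which all $y_c$ are positive, let $\hat p$ be the vector $(2^{-t_1-\dots-t_c}y_c(p))_{c=0}^d$, scaled so that its largest entry is $1$. Thus $\log(\hat p_c/\hat p_{c-1})=r_c(p)-t_c$. We say that $p$ \emph{peaks on} $B=\{a,\dots,b\}$ if $r_c(p)-t_c$ is at least $\Gamma_0$ for $c\le a$, is zero for $a<c\le b$, and is at most $-\Gamma_0$ for $c>b$. In that case $\hat p$ equals $1$ on $B$ and is at most $\xi$ elsewhere.

\begin{lemma}\label{lem:deep}
Let $B_1,\dots,B_k$ divide $\{0,\dots,d\}$ into consecutive intervals. Suppose that $v_l$ peaks on $B_l$ for each $l$, and that $w_c$ peaks on $\{c\}$ for each $c$. Let $z=\sum\lambda_lv_l$ be the convex combination determined by
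\begin{equation}\label{eq:weights}
\lambda_{l+1}\,y_c(v_{l+1})=2^{t_c}\lambda_l\,y_{c-1}(v_l),\qquad c=\min B_{l+1}.
\end{equation}
Then $z\in\conv\{w_0,\dots,w_d\}$.
\end{lemma}
\begin{proof}
Let $\Phi$ be the linear map with $\Phi(1,p)=(2^{-t_1-\dots-t_c}y_c(p))_c$. By \eqref{eq:weights}, the vectors $\lambda_l\Phi(1,v_l)$ have the same largest entry. So $\Phi(1,z)$ is a positive multiple of $\sum_l\hat v_l$, whose entries lie in $[1,1+d\xi]$. The matrix with columns $\hat w_c$ differs from the identity by at most $\xi$ in each entry. Hence this matrix and $\Phi$ are invertible, and $\sum_l\hat v_l=\sum_c\chi_c\hat w_c$ with all $\chi_c\in[1/2,2]$. Thus $(1,z)$ is a positive combination of the vectors $(1,w_c)$.
\end{proof}

The same matrix shows that if $2d+1$ sets are $\Gamma$-stretched, then $y_0,\dots,y_d$ form a basis of the affine functions: take $w_c\in A_{2c+1}$, and take for $t_c$ a value of $r_c$ on $A_{2c}$.

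\paragraph{Frames and cuts.}
A \emph{frame} consists of functions $y_0,\dots,y_d$ and finite $\Gamma$-stretched sets $A_i$, indexed by $-10d\le i\le20d+10$. Reversal sends the position $i$ to $10d+10-i$, and the index $c$ of $r_c$ to $d+1-c$. A number $t_c$ is \emph{admissible} if
\[
\min_{A_{10c-2}}r_c\le t_c\le\max_{A_{10c+2}}r_c .
\]
A \emph{cut set} is a set $F\subseteq\{1,\dots,d\}$ that contains at least one of any two consecutive indices. Cutting $\{0,\dots,d\}$ between $c-1$ and $c$ for each $c\in F$ produces $k=|F|+1$ blocks $B_l$, each of size one or two. In the \emph{standard placement} we choose arbitrary points
\[
v_l\in A_{10c}\ \text{ if } B_l=\{c-1,c\},\qquad v_l\in A_{10c+4}\ \text{ if } B_l=\{c\},\qquad w_c\in A_{10c+5}.
\]
For a block $B_l=\{c-1,c\}$ we put $t_c=r_c(v_l)$.

\begin{corollary}\label{cor:std}
In the standard placement, if $t_c$ is admissible for every $c\in F$, then the point $z$ given by \eqref{eq:weights} lies in $\conv\{w_0,\dots,w_d\}$.
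\end{corollary}
\begin{proof}
We have $r_c\le t_c-\Gamma$ at positions up to $10c-3$, and $r_c\ge t_c+\Gamma$ at positions from $10c+3$ on. So all the points peak as Lemma~\ref{lem:deep} requires.
\end{proof}

\section{Piercing with low-dimensional simplices}\label{sec:select}

\subsection{Integer coordinates: proof of Theorem~\ref{thm:grid}}
Let the list of a tuple of at most $k$ points consist of its convex combinations in which the ratios of consecutive weights are powers $2^i$, with $|i|\le C\log U$ for a large constant $C$. The lists have length $O(\log^{k-1}U)$.

Sample a large constant number of points independently from an $\eps$-heavy set $X$. By Ramsey's theorem there is a long subsequence in which the dimension of the affine hull of $m\le d+1$ terms depends only on $m$. This subsequence is in general position in its affine hull, of some dimension $j$. If $j=0$, one term lies in the convex hull of another.

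Otherwise, project the affine hull injectively to $j$ of the coordinates and apply Lemma~\ref{lem:seq}. We obtain a frame of singletons on which the $y_c$ take integer values between $1$ and $O(U^d)$. Let $F$ consist of the even indices, so that there are at most $k$ blocks. Each admissible range has length at least $4\Gamma$. So we can choose admissible values $t_c$ for which the ratios in \eqref{eq:weights} are powers of two, with exponents $O(\log U)$. By Corollary~\ref{cor:std}, the list of at most $k$ sample points meets the convex hull of at most $d+1$ other sample points.

Some fixed choice of indices succeeds with constant probability. Fixing the latter points suitably shows that $X$ is $\Omega(1)$-served, and Lemma~\ref{lem:lists} finishes the proof. \qed

\subsection{The Selection Theorem}
With arbitrary coordinates there are too many ratios to try. Most of the ratios will instead be read off the partition $\V_j(P,s)$.

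\begin{theorem}\label{thm:select}
Let $d\ge4$ and $j\in\{d-1,d-2\}$. There is an $\eta>0$, depending only on $d$, such that for every fixed $s$ the $\eps$-heavy sets that are $\eta$-spread in $\V_j(P,s)$ can be pierced by
\[
\tilde O\big(\eps^{-\lceil d/2\rceil-1}\big)\ \text{ points if } j=d-1,\qquad
\tilde O\big(\eps^{-\lfloor d/2\rfloor-4}\big)\ \text{ points if } j=d-2 .
\]
\end{theorem}

There are $O(1)$ classes in Lemma~\ref{lem:narrow}(b), so we may treat one class at a time.

\begin{lemma}\label{lem:boxes}
For every $L$ there are $\eta,\kappa_1>0$, depending only on $d$ and $L$, with the following property. Each class of $\eta$-spread $\eps$-heavy sets can be assigned affine functions $u_0,\dots,u_j$ on $\R^j$, and $2\Gamma$-stretched boxes $Q_1,\dots,Q_L\subset\R^j$, so that $\mu_X(\pi_j^{-1}Q_i)\ge\kappa_1$ for all $i$ and all $X$ in the class.
\end{lemma}
\begin{proof}
Pick one set $X_0$ of the class. Apply Lemma~\ref{lem:frac} in $\R^j$, with every $X_i$ equal to $\pi_j(X_0)$, and take the boxes of the resulting sets. Each holds a fraction $2\kappa_1$ of $X_0$, say. If $(3j+2)\eta\le\kappa_1$, then Lemma~\ref{lem:narrow}(b) gives the claim.
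\end{proof}

We also regard the $u_a$ as functions on $\R^d$. Fix a point $o_i$ in each $Q_i$, and let $\Theta$ be the set of all numbers $\pm\log(u_a(o_i)/u_{a-1}(o_i))$. For points $v,v'$ with weights $\lambda,\lambda'>0$, call the ratio $\lambda'/\lambda$ \emph{canonical} if
\[
\lambda'u_{a'}(v')=2^\theta\lambda u_a(v)\qquad\text{for some $a$, $a'$ and some }\theta\in\Theta .
\]
We use this only where all the $u_a$ are positive. A pair $v,v'$ then has $O(1)$ canonical ratios, and they depend on the class but not on the individual set $X$.

An index $c$ of a frame is \emph{tunable} if, for all $v\in A_i$ and $v'\in A_{i'}$ with $0\le i\le10c-4$ and $10c+4\le i'\le10d+10$, some canonical ratio makes
\[
t_c=\log\frac{\lambda'y_c(v')}{\lambda y_{c-1}(v)}
\]
admissible. This notion is invariant under reversal.

\begin{lemma}\label{lem:frame}
If $L$ is large enough in terms of $d$, then every $X$ in the class has a frame such that
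\begin{enumerate}
\item[(i)] $A_i\subseteq X$ and $|A_i|\ge\kappa|X|$ for all $i$, where $\kappa>0$ depends only on $d$;
\item[(ii)] $u_0,\dots,u_j$ occur among $y_0,\dots,y_d$;
\item[(iii)] at least $j$ of the indices $1,\dots,d$ are tunable.
\end{enumerate}
\end{lemma}
We call the functions in (ii) \emph{visible}, and the other $d-j$ functions \emph{hidden}.
\begin{proof}
Apply Lemma~\ref{lem:frac} to the sets $X\cap\pi_j^{-1}Q_i$. This gives a basis $y_0,\dots,y_d$ and a long $2\Gamma$-stretched sequence of sets $A_i$ that satisfy (i) and lie over distinct boxes, in the order of the boxes.

\emph{The visible functions.} Expand each $u_a$ in this basis, and consider two nonzero terms of the expansion. The logarithm of the ratio of their absolute values grows by at least $2\Gamma$ from each $A_i$ to the next. So it is at most $-\Gamma$ before one exceptional set and at least $\Gamma$ after it. There are $O(d^3)$ exceptional sets in all. Keep a long run of consecutive sets that avoids them. On this run, $u_a$ is within a factor $2$ of a positive multiple of a single function $y_{e(a)}$.

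Since $\log(u_a/u_{a-1})$ grows by at least $2\Gamma$ from each set to the next, we have $e(a-1)<e(a)$. Replace $y_{e(a)}$ by $u_a$ for all $a$. The sets remain $\Gamma$-stretched, and (ii) holds.

\emph{The tunable indices.} Pick a point $p_i$ in each $A_i$. Suppose that $u_{a-1}=y_b$ and $u_a=y_{b'}$, and put $\varrho=\log(u_a/u_{a-1})=\sum_{b<e\le b'}r_e$. For $b\le c\le b'$ and $i<i'<i''$, let
\[
G_c(i,i',i'')=\varrho(p_{i'})-\sum_{b<e\le c}r_e(p_i)-\sum_{c<e\le b'}r_e(p_{i''}).
\]
Always $G_b<0<G_{b'}$. By Ramsey's theorem, pass to a subsequence in which, for all $a$ and $c$, the truth of $G_c\ge0$ does not depend on the triple. Index this subsequence as a frame, with first index $i_-$ and last index $i_+$. For each $a$ there is then a $c\in(b,b']$ such that $G_{c-1}<0\le G_c$ for all triples.

We show that this $c$ is tunable. Let $\theta=\varrho(o)$, where $o$ is the chosen point of the box $Q_i$ over which $A_{10c}$ lies. Then $\theta\in\Theta$ and $\varrho(p_{10c-1})\le\theta\le\varrho(p_{10c+1})$. The canonical ratio given by $\lambda'u_a(v')=2^\theta\lambda u_{a-1}(v)$ yields
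\[
t_c=\theta-\sum_{b<e<c}r_e(v)-\sum_{c<e\le b'}r_e(v').
\]
By the monotonicity of the $r_e$,
\begin{align*}
t_c-r_c(p_{10c-2})&\ge G_c(10c-2,\,10c-1,\,i_+)\ge0,\\
t_c-r_c(p_{10c+2})&\le G_{c-1}(i_-,\,10c+1,\,10c+2)<0.
\end{align*}
So $t_c$ is admissible. The $j$ values of $a$ give distinct indices $c$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:select}}
Let the list of a tuple consist of its convex combinations in which all ratios of consecutive weights are canonical. These lists have length $O(1)$. Suppose that the frame of $X$ has a cut set $F$ made of tunable indices. Fix the points $w_c$ of the standard placement, and let the $k=|F|+1$ points $v_l$ range over their sets $A_i$. Corollary~\ref{cor:std} shows that $X$ is $\kappa^k$-served. By Lemma~\ref{lem:lists}, all such sets are pierced by $\tilde O(\eps^{-k})$ points.

Suppose that all indices, except possibly one index $g$, are tunable. This always holds when $j=d-1$. Let $F$ consist of the indices whose parity differs from that of $g$. Then $k\le\lceil d/2\rceil+1$.

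Suppose next that $j=d-2$ and that two indices $g<g'$ are not tunable. If $g'>g+1$, take
\[
F=\{c<g':c\not\equiv g \bmod 2\}\cup\{c\ge g'-1:c\not\equiv g'\bmod 2\}.
\]
This is a cut set that avoids $g$ and $g'$, and $k\le\lfloor d/2\rfloor+3$. The remaining case is covered by the following statement, proved in Section~\ref{sec:guess}. \qed

\begin{proposition}\label{prop:guess}
Let $j=d-2$. The sets of the class whose frames have two consecutive indices that are not tunable can be pierced by $\tilde O(\eps^{-\lfloor d/2\rfloor-4})$ points.
\end{proposition}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

\subsection{The recurrences}
Let $d\ge4$ and $j=\alpha_d$. We have $\lceil d/2\rceil+1\le d-1$ for $d\ge4$, and $\lfloor d/2\rfloor+4\le d-2$ for $d\ge11$. So Lemma~\ref{lem:narrow}(a) and Theorem~\ref{thm:select} give, for every fixed $s$,
\begin{equation}\label{eq:rec}
f(\eps)\le s\cdot f(c_0\eta s^{1/j}\eps)+\tilde O(\eps^{-j}),
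\end{equation}
where $c_0$ and $\eta$ do not depend on $s$.

Now let $d=3$, and write $p^\perp=\pi_2(p)$. Following \cite{Rubin}, call $X$ \emph{$\delta$-punctured} if at least $\delta|X|^4$ quadruples $(a,b,c,p)\in X^4$ have $p^\perp$ in the interior of the triangle $a^\perp b^\perp c^\perp$. Otherwise call $X$ \emph{$\delta$-hollow}. The next two theorems are proved in Sections~\ref{sec:punct} and~\ref{sec:hollow}.

\begin{theorem}\label{thm:punct}
Let $d=3$. For every $\delta>0$ there is a $c_\delta>0$ such that, for every fixed $s$, the $\delta$-punctured $\eps$-heavy sets can be pierced by $s\cdot f(c_\delta s^{1/2}\eps)+\tilde O(\eps^{-2})$ points.
\end{theorem}

\begin{theorem}\label{thm:hollow}
Let $d=3$. For every $0<\rho\le1/2$ there are $\delta,c'_\rho>0$ and an integer $r\ge1$, with $r=O(\rho^{-1}\log\rho^{-1})$, such that for every fixed $s$ the $\delta$-hollow $\eps$-heavy sets can be pierced by
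\[
s\cdot f(c'_\rho s^{1/2}\eps)+\sum_{i\ge0}C_12^i\,f\big(c_1\eps\max\{1/\rho,\,2^i/r\}\big)+O(1)
\]
points. Here $C_1,c_1>0$ are absolute constants, and the last term depends only on $\rho$ and $s$.
\end{theorem}

\subsection{Solving the recurrences}
Put $\alpha=\alpha_d+\gamma$. Both recurrences have the form
\[
f(\eps)\le\sum_i a_if(b_i\eps)+C\eps^{-\alpha}.
\]
Suppose that all $b_i\ge2$ and that $\sum a_ib_i^{-\alpha}\le1/2$. Since $f$ vanishes above $1$, induction on $\lceil\log(1/\eps)\rceil$ then gives $f(\eps)\le2C\eps^{-\alpha}$.

In \eqref{eq:rec} both conditions hold for large $s$, because $s\cdot s^{-\alpha/j}=s^{-\gamma/j}$. For $d=3$, the sum in Theorem~\ref{thm:hollow} contributes
\[
\sum_{i\ge0}C_12^i\big(c_1\max\{1/\rho,2^i/r\}\big)^{-\alpha}=O(r\rho^{\alpha-1})=O(\rho^\gamma\log\rho^{-1}).
\]
Choose $\rho$ so that this is at most $1/4$ and $c_1/\rho\ge2$. This fixes $\delta$, $c'_\rho$ and $c_\delta$. Then choose $s$ so large that the other two recursive terms have $b_i\ge2$ and together contribute at most $1/4$. \qed

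\section{Guessing one weight: proof of Proposition~\ref{prop:guess}}\label{sec:guess}

We now have to cut at an index that is not tunable. The required ratio of weights may be arbitrarily large or small, but we show that it can be located well enough with few guesses.

\subsection{There are few scales}
The first lemma is a quantitative relative of the fact that the rational rank of a valuation is bounded by the transcendence degree. Its proof is the pigeonhole argument of Siegel's lemma.

\begin{lemma}\label{lem:scales}
Fix $D,H\ge1$ and $x\in\R^m$. Consider all numbers $\big|\log|E(x)/E'(x)|\big|$, where $E,E'$ are integer polynomials that do not vanish at $x$, have degree at most $D$, and have coefficients of total absolute value at most $H$. These numbers meet only $O_{D,H}(m)$ of the intervals $[2^i,2^{i+1})$, $i\ge0$.
\end{lemma}
\begin{proof}
If they meet $3T$ intervals, we can pick $\ell_i=\log|E_i(x)/E'_i(x)|$, for $1\le i\le T$, with $\ell_1\ge1$ and $\ell_{i+1}\ge4\ell_i$. For $J\subseteq\{1,\dots,T\}$ let $\Pi_J=\prod_{i\in J}E_i\prod_{i\notin J}E'_i$. Any two of the $2^T$ positive numbers $|\Pi_J(x)|$ differ by a factor of at least $2$. So no nontrivial combination of the $\Pi_J$ with coefficients $0,\pm1$ vanishes at $x$, and the $2^{2^T}$ subset sums of the $\Pi_J$ are distinct polynomials.

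Each subset sum has degree at most $DT$ and integer coefficients of absolute value at most $(2H)^T$. Hence
\[
2^T\le\binom{DT+m}{m}\log\big(2(2H)^T+1\big).
\]
For $T=Cm$ the binomial coefficient is at most $(e(DC+1))^m$, so the inequality fails when $C$ is a large constant.
\end{proof}

Let $R$ be a set of $m$ points in $\R^d$, and let $u$ be an affine function. A \emph{gauge} is a function
\[
\psi(p)=\log\left|\frac{y(p)}{u(p)}\right|-\log\left|\frac{y(b)}{u(b)}\right|,\qquad y(p)=\det(x_1,\dots,x_d,p),
\]
where $x_1,\dots,x_d,b\in R$ and $y(b)u(b)\ne0$. It is defined where $y(p)u(p)\neq0$.

\begin{lemma}\label{lem:window}
The ray $[\Gamma,\infty)$ can be divided into $O(m)$ intervals $I$, and each pair $(p,I)$ with $p\in\R^d$ can be assigned a set $W(p,I)$ of $O(1)$ reals, with the following property. For every gauge with $\psi(p)\in I$, some $\phi\in W(p,I)$ satisfies $|\psi(p)-\phi|\le\frac1{10}\min I$.
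\end{lemma}
\begin{proof}
Consider $d+2$ gauges $\psi_i$ defined at $p$, with data $y^{(i)}$ and $b_i$. The functions $y^{(i)}$ are linearly dependent. By Cramer's rule, a minimal dependent subfamily satisfies a relation $\sum_i\beta_iy^{(i)}=0$ whose coefficients are nonzero minors of its coefficient matrix, up to sign. At $p$, the two largest terms of this relation are within a factor $d+1$ of each other. If their indices are $i$ and $i'$, then $|\psi_i(p)-\psi_{i'}(p)|$ differs by at most $\log(d+1)$ from
\begin{equation}\label{eq:base}
\left|\log\left|\frac{\beta_{i'}\,u(b_i)\,y^{(i')}(b_{i'})}{\beta_i\,y^{(i)}(b_i)\,u(b_{i'})}\right|\right| .
\end{equation}
The numerator and denominator here do not involve $p$. They are integer polynomials, of bounded degree and coefficients, in the coordinates of $R$ and the coefficients of $u$. So Lemma~\ref{lem:scales} applies to the collection of all possible numbers \eqref{eq:base}.

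Mark the interval $[2^i\Gamma,2^{i+1}\Gamma)$, $i\ge0$, if one of these numbers lies in $[2^i\Gamma/20,\,2^{i+2}\Gamma]$. There are $O(m)$ marked intervals. Divide the ray into the marked intervals and the maximal runs of unmarked ones. For a marked $I$, let $W(p,I)$ consist of eleven equally spaced numbers.

Let $I=[M,M')$ be a run, possibly with $M'=\infty$. No number \eqref{eq:base} lies in $[M/20,2M']$. Let $W(p,I)$ be a maximal set of values $\psi(p)\in I$ that are pairwise more than $M/10$ apart. If it had $d+2$ elements, the first paragraph would give a number \eqref{eq:base} between $M/10-\log(d+1)\ge M/20$ and $2M'$, a contradiction.
\end{proof}

\subsection{The lists}
By Theorem~\ref{thm:HW} there is a set $R\subseteq P$ of $m=\tilde O(1/\eps)$ points that meets every box containing $\kappa\eps n$ points of $P$. In particular, $R$ meets every box of every frame from Lemma~\ref{lem:frame}. Apply Lemma~\ref{lem:window} to $R$ and each of the functions $u=u_a$.

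Enlarge the lists of Section~\ref{sec:select} as follows. At most one of the ratios of consecutive weights may now be \emph{guessed} instead of canonical. This means that
\begin{equation}\label{eq:guess}
\lambda'u(v')=2^{M/2-\phi}\lambda u(v)
\end{equation}
for some $u=u_a$, some interval $I$ with left endpoint $M$, and some $\phi\in W(v',I)$. The lists have length $O(m)$.

We show that each set $X$ in the proposition is $\Omega(1/m)$-served by tuples of length $k\le\lfloor d/2\rfloor+2$. Lemma~\ref{lem:lists} then gives a net of size $\tilde O(m^2\eps^{-k})$, as required.

\subsection{The analysis}

\paragraph{The cuts.}
Let $g$ and $g+1$ be the indices that are not tunable. After a possible reversal, one of them is an index $c<d$ for which $u:=y_{c-1}$ is visible. Indeed, if $y_{g-1}$ is visible, take $c=g$. If $y_{g+1}$ is visible, reverse the frame and do the same. Otherwise these are the two hidden functions, so $y_g$ is visible. Then take $c=g+1$, reversing first if $g+1=d$.

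The other index that is not tunable is $c-1$ or $c+1$. Use the cut set
\[
F=\big(\{\dots,c-4,c-2,c\}\cup\{c+2\}\cup\{c+3,c+5,\dots\}\big)\cap\{1,\dots,d\}.
\]
All cuts other than $c$ are tunable. One block is $\{c,c+1\}$, and it is followed by the block $\{c+2\}$ unless $c+1=d$. The number of blocks is at most $\lfloor d/2\rfloor+2$.

\paragraph{A gauge that measures $r_c$.}
Choose $x_1,\dots,x_d\in R$ in distinct boxes of the frame, in increasing order. Take the first $c$ at negative positions and the others at positions beyond $10d+10$. Expand $y=\det(x_1,\dots,x_d,\cdot)$ in the basis $y_0,\dots,y_d$.

Since $y(x_i)=0$, the two largest terms at $x_i$ are within a factor $d$ of each other. Let their indices be $a_i<a'_i$. In every later box, term $a'_i$ exceeds each term of smaller index by a factor of at least $2^\Gamma/d$. In every earlier box, term $a_i$ likewise exceeds each term of larger index. The first fact gives $a'_i\le a_{i+1}$, which forces $a_i=i-1$ and $a'_i=i$ for all $i$. Therefore term $c$ exceeds all the others by a factor $2^\Gamma/d$ in the boxes at positions $0,\dots,10d+10$.

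Choose $b\in R$ in the box of $A_{10c}$. The gauge defined by $y$, $u$ and $b$ then satisfies
\[
|\psi(p)-(r_c(p)-r_c(b))|\le1\qquad\text{for all } p\in A_{10c+10}.
\]
In particular $\psi\ge\Gamma$ on $A_{10c+10}$. By pigeonhole, there is an interval $I$, with left endpoint $M$, for which $A'=\{p\in A_{10c+10}:\psi(p)\in I\}$ has $\Omega(|X|/m)$ points.

\paragraph{The placement.}
Use the standard placement with two changes. The point $v^*$ of the block $\{c,c+1\}$ ranges only over $A'$, and $w_c$ is a point of $A'$ that minimizes $r_{c+1}$. All the points $w_a$ are fixed, and there are $\Omega(|X|^k/m)$ choices for the tuple of points $v_l$.

At the tunable cuts use canonical ratios that make the values $t_e$ admissible. At the cut $c$ use \eqref{eq:guess} with $v'=v^*$ and $|\psi(v^*)-\phi|\le M/10$. This gives $t_c=M/2-\phi+r_c(v^*)$, so $|t_c-r_c(b)-M/2|\le M/10+1$. Since $M\ge\Gamma$, and $r_c\ge r_c(b)+M-1$ on $A'$, we get
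\[
r_c(b)+\Gamma_0\le t_c\le\min_{A'}r_c-\Gamma_0 .
\]
Consequently all the points $v_l$ and $w_a$ peak as in Lemma~\ref{lem:deep}, with one exception. For $w_c$ we only know that $r_{c+1}(w_c)\le r_{c+1}(v^*)=t_{c+1}$. Thus $\hat w_c$ has the entry $1$ at $c$, some entry $\omega\in(0,1]$ at $c+1$, and entries at most $\xi$ elsewhere.

\paragraph{The point $z$ lies in the simplex.}
Up to errors of at most $\xi$ in each entry, the matrix with columns $\hat w_a$ is the identity with one extra entry $\omega$. So we can still write $\sum_l\hat v_l=\sum_a\chi_a\hat w_a$, and $\chi_a\in[1/2,2]$ for all $a\ne c+1$. It remains to prove that $\chi_{c+1}\ge0$.

Apply the functional $D(x)=x_{c+1}-x_c$. We have $D(\hat v^*)=0$, $D(\hat w_c)\le0$ and $D(\hat w_{c+1})>0$. The other points fall into two groups.

\emph{Blocks before $c$.} Let $\delta_-=2^{r_c(w_{c-1})-t_c}$, which is entry $c$ of $\hat w_{c-1}$. Then $D(\hat w_{c-1})\le-\delta_-/2$, and $D(\hat w_a)\le0$ for all $a<c$. Each $v_l$ of this group lies at an earlier position than $w_{c-1}$. So its entry $c$ is at most $2^{r_c(v_l)-t_c}\le\xi\delta_-$, and $D(\hat v_l)\ge-\xi\delta_-$.

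\emph{Blocks after $c+1$.} If there are none, put $\delta_+=0$. Otherwise let $v^+$ be the point of the block $\{c+2\}$, and let $\delta_+=2^{t_{c+2}-r_{c+2}(v^+)}$, which is entry $c+1$ of $\hat v^+$. Then $D(\hat v^+)\ge\delta_+/2$, and $D(\hat v_l)\ge0$ for all $v_l$ of this group. Each $w_a$ with $a\ge c+2$ lies at a later position than $v^+$. So $D(\hat w_a)\le2^{t_{c+2}-r_{c+2}(w_a)}\le\xi\delta_+$.

Summing up,
\[
\chi_{c+1}D(\hat w_{c+1})=\sum_lD(\hat v_l)-\sum_{a\ne c+1}\chi_aD(\hat w_a)\ge\Big(\frac14-d\xi\Big)\delta_-+\Big(\frac12-2d\xi\Big)\delta_+>0 .
\]
As in Lemma~\ref{lem:deep}, it follows that $z\in\conv\{w_0,\dots,w_d\}$. Hence $X$ is $\Omega(1/m)$-served. \qed

\section{Piercing the punctured sets: proof of Theorem~\ref{thm:punct}}\label{sec:punct}

Let $X$ be $\delta$-punctured and $\eps$-heavy. By averaging, there are $a,b,c\in X$ such that the interior of the triangle $a^\perp b^\perp c^\perp$ contains the projections of at least $\delta|X|$ points of $X$. At least half of these points lie on one side of the triangle $abc$, say below it; the other case is symmetric. They form a $(\delta\eps/2)$-heavy set $Y$.

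Let $L$ be a large absolute constant, and take $\eta$ from Lemma~\ref{lem:boxes} with $j=2$. If $Y$ is $\eta$-narrow in $\V_2(P,s)$, it is pierced by the net of Lemma~\ref{lem:narrow}(a), which accounts for the recursive term. Otherwise, the class of $Y$ has functions $u_0,u_1,u_2$ and boxes $Q_1,\dots,Q_L$. Let the list of a pair of points consist of its convex combinations with a canonical ratio.

Choose $p_i\in Y\cap\pi_2^{-1}Q_i$ uniformly and independently. For three of these points in increasing order, the determinant of the values of $u_0,u_1,u_2$ is positive, because its diagonal term dominates. So the points $p_i^\perp$ form a convex polygon in this order. For $i_1<i_2<i_3<i_4$, the segments $p_{i_1}p_{i_3}$ and $p_{i_2}p_{i_4}$ therefore cross in the projection, and one passes above the other.

By Ramsey's theorem there are six points for which the outcome is the same for all quadruples. Reversal exchanges the two outcomes. So we may rename the six points $p_1,\dots,p_6$, and their boxes accordingly, so that $p_{i_2}p_{i_4}$ is always the upper segment.

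Apply Lemma~\ref{lem:deep} in the plane, with the functions $u_0,u_1,u_2$, the blocks $\{0,1\}$ and $\{2\}$, and
\[
(v_1,v_2)=(p_2^\perp,p_6^\perp),\quad(w_0,w_1,w_2)=(p_1^\perp,p_3^\perp,p_5^\perp),\quad t_1=r_1(p_2^\perp),\quad t_2=r_2(o_4).
\]
The resulting ratio is canonical. So the list of $(p_2,p_6)$ contains a point $z$ whose projection lies in the triangle $p_1^\perp p_3^\perp p_5^\perp$.

In the projection, the segment $p_2p_6$ enters this triangle through $p_1p_3$ and leaves it through $p_1p_5$. It passes above both of these edges, so $z$ lies above the triangle $p_1p_3p_5$. It also lies below the triangle $abc$, since $p_2$ and $p_6$ do. Hence $z\in\conv\{a,b,c,p_1,p_3,p_5\}$.

Some fixed choice of the six indices and of their direction succeeds with constant probability. Fixing $p_1,p_3,p_5$ suitably shows that $X$ is $\beta$-served by pairs, with $\beta>0$ depending only on $\delta$. Lemma~\ref{lem:lists}, applied to each of the $O(1)$ classes, gives $\tilde O(\eps^{-2})$ points. \qed

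\section{Piercing the hollow sets: proof of Theorem~\ref{thm:hollow}}\label{sec:hollow}

As in \cite{Rubin}, we use the fact that a hollow set visits few cells of an arrangement. The new ingredient is an arrangement in which every plane cuts the cells shallowly on average.

\subsection{Step 1: the arrangement}
For a cell $\Delta$ of an arrangement of planes, put $P_\Delta=P\cap\Delta$. We want an arrangement such that every open halfspace $h$ satisfies
\begin{equation}\label{eq:shallow}
\sum_\Delta\min\{|P_\Delta\cap h|,\,|P_\Delta\setminus h|\}\le\rho n .
\end{equation}
Start with no planes. While some $h$ violates \eqref{eq:shallow}, add a non-vertical plane that avoids $P$ and splits $P$ as $h$ does. The binary entropy of $\theta$ is at least $2\min\{\theta,1-\theta\}$. So each step increases the entropy of the cell of a random point of $P$ by at least $2\rho$. After $t$ steps this entropy is at most $3\log(t+1)$. Hence the process stops with at most $r$ planes, for an integer $r=O(\rho^{-1}\log\rho^{-1})$ that depends only on $\rho$.

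\subsection{Step 2: thin sets}
For each nonempty $P_\Delta$ fix a centerpoint $o_\Delta$. Thus every closed halfspace containing $o_\Delta$ contains at least a quarter of $P_\Delta$. Write $o(x)=o_\Delta$ for $x\in P_\Delta$. Call $X$ \emph{thin} if, for some open halfspace $h$, at least $|X|/8$ points $x\in X$ have $x\in h$ and $o(x)\notin h$.

The sets that are not thin can be pierced by $O(1)$ points. Indeed, take a finite family of probability distributions on the points $o_\Delta$ that is $1/16$-dense in the $\ell_1$-norm, and take a centerpoint of each. Given $X$, let $z$ be the centerpoint of a member of the family that is $1/16$-close to the distribution of $o(x)$, $x\in X$. If $z\notin\conv X$, some open halfspace $h$ contains $X$ but not $z$. Then $o(x)\notin h$ for a fraction of at least $1/4-1/16$ of $X$, so $X$ is thin.

\subsection{Step 3: a hollow set visits few cells}
Put
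\[
\zeta=\frac1{1000r},\qquad\eta=\zeta/4,\qquad\delta=\big(4000r^2(6r+1)\big)^{-4}.
\]
The sets that are $\eta$-narrow in $\V_2(P,s)$ are pierced by Lemma~\ref{lem:narrow}(a), which accounts for the first term of the theorem. Color $P$ by the cells of the arrangement. Consider a class of $\eta$-spread sets from Lemma~\ref{lem:narrow}(b), and pick a set $X_0$ in it.

Let $H$ be a plane of the arrangement, and let $B^+$ and $B^-$ be the points of $P$ above and below $H$. Call an open halfplane $g\subset\R^2$ \emph{$+$-light} if $\mu_{X_0}(B^+\cap\pi_2^{-1}g)\le\zeta$. Define \emph{$-$-light} in the same way.

Suppose that some point $z\in\R^2$ lies in no light halfplane. For every $X$ in the class, each open halfplane containing $z$ then contains projections of points of both $X\cap B^+$ and $X\cap B^-$, because $\zeta>2\eta$. So the vertical line over $z$ meets $\conv X$ both above and below $H$. The point of $H$ over $z$ pierces the whole class, and we add it to the net.

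We may therefore assume that, for every $H$, the light halfplanes cover $\R^2$. By Helly's theorem, three of them cover $\conv\pi_2(P)$. Let $X$ be in the class. For each $H$, discard the points of $X\cap B^+$ that lie over a chosen $+$-light halfplane, and the points of $X\cap B^-$ that lie over a chosen $-$-light halfplane. In total we discard at most $3r(\zeta+2\eta)|X|\le|X|/200$ points. For a remaining point $x$, the side of each $H$, and hence the cell of $x$, is determined by its \emph{pattern}: the set of chosen halfplanes that contain $x^\perp$.

There are at most $3r$ chosen halfplanes, and so at most $20r^2$ patterns. Call a pattern \emph{popular} if at least $|X|/(4000r^2)$ points of $X$ have it. The other patterns account for at most $|X|/200$ points.

Points in convex position have at most $6r$ patterns, since each halfplane cuts out an interval of their cyclic order. Suppose that $6r+1$ patterns are popular, and pick a random point of $X$ with each of them. One projection always lies inside the triangle of three others. For some fixed ordered quadruple of patterns this has probability at least $(6r+1)^{-4}$, so $X$ is $\delta$-punctured. We conclude that if $X$ is $\delta$-hollow, then some $6r$ cells contain at least $0.99|X|$ of its points.

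\subsection{Step 4: the recursive nets}
For each $i\ge0$ with $2^i\le n$, and each cell with $|P_\Delta|>n/2^{i+1}$, apply Theorem~\ref{thm:shallow} to $P_\Delta$ with $m=n/2^i$. For each $i$ this gives $O(2^i)$ subsets in total, each of size $O(n/2^i)$. Take a weak net for each subset, with parameter $c_1\eps\max\{1/\rho,2^i/r\}$. These nets account for the sum in the theorem.

Let $X$ be a $\delta$-hollow $\eps$-heavy set that is not yet pierced. By Step~2 it is thin, with some halfspace $h$. Among the $6r$ cells of Step~3, keep those with $o_\Delta\notin h$. They contain at least $|X|/8-|X|/100\ge\eps n/10$ points of $X\cap h$.

Put $m_\Delta=|P_\Delta\cap h|$. In a kept cell we have $m_\Delta\le3|P_\Delta\setminus h|$, by the choice of $o_\Delta$. So \eqref{eq:shallow} gives $\sum m_\Delta\le3\rho n$, and $\sum(m_\Delta+\rho n/r)\le9\rho n$, where both sums run over the kept cells. Hence some kept cell satisfies
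\[
|X\cap h\cap\Delta|\ge\frac{\eps}{90}\Big(\frac{m_\Delta}{\rho}+\frac nr\Big).
\]
Choose $i$ with $n/2^{i+1}<m_\Delta\le n/2^i$. One of the subsets of size $O(n/2^i)$ contains $P_\Delta\cap h$. If $c_1$ is a small enough absolute constant, $X$ contains a fraction of at least $c_1\eps\max\{1/\rho,2^i/r\}$ of this subset. So $X$ is pierced by its net. \qed

\section{Concluding remarks}\label{sec:final}
\begin{itemize}
\item Theorem~\ref{thm:main} does not determine the exponent of $f_d$ in any dimension. For large $d$ it lies between $\sqrt{d/2}-O(1)$ \cite{BBZ} and $d-2$. By Theorem~\ref{thm:grid}, a lower bound with exponent above $\lceil(d+1)/2\rceil$ cannot come from integer point sets whose coordinates have $\eps^{-o(1)}$ bits.

\item Our method stops at three hidden functions. They may behave like $e$, $et$, $et^2$, where $t$ varies moderately and $e$ varies enormously. The construction would then need $\log(e(v)/e(v'))$ up to an additive constant, and Lemma~\ref{lem:window} does not give that precision. Removing this obstacle, or finding a cheaper recursion for sets that are flat in several directions, is the natural route to an exponent close to $d/2$.

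\item Theorem~\ref{thm:main} can be substituted into the bound of Keller, Smorodinsky and Tardos \cite{KST} for the Hadwiger--Debrunner numbers, exactly as in the last section of \cite{Rubin}. This replaces the exponents of \cite{Rubin} by $\alpha_d$ in the resulting estimates.
\end{itemize}

\end{document}
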